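\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\eee}{\mathrm{e}}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\zz}{{\bm z}}
\newcommand{\rr}{{\bm\rho}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathbb{X}}

\title{On the computation of cluster expansions\\ and of their radius of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that cluster expansions of repulsive systems can be computed to high order in randomized polynomial time. For any gas of $n$ hard-core polymers with positive activities, the term of order $k$ is obtained with relative error $\eps$ in time polynomial in $n$, $k$ and $1/\eps$. It follows that the true radius of convergence, which is also the threshold in Shearer's optimal form of the Lov\'asz local lemma, has a fully polynomial randomized approximation scheme. The partition function can be evaluated in the whole complex domain of convergence, in time polynomial in the inverse distance to its boundary. For fluids with a non-negative pair potential we obtain in the same way the $k$-th Mayer coefficient and the radius of convergence of the Mayer series, with polynomial bounds that depend neither on the potential nor on the dimension. The proofs solve the Kirkwood-Salsburg equations order by order, using a stored sample of small clusters to guide the sampling of larger ones.
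\end{abstract}

\section{Introduction}

A convergence criterion replaces a question that seems intractable, whether a cluster expansion converges, by inequalities that can be checked. For hard-core polymer gases the standard criteria are those of Gruber and Kunz~\cite{GK}, Koteck\'y and Preiss~\cite{KP}, Dobrushin~\cite{Dob} and Fern\'andez and Procacci~\cite{FP}. Bissacot, Fern\'andez and Procacci~\cite{BFP} compared them by means of the Kirkwood-Salsburg (KS) equations, and concluded that further progress needs majorants of the correlations that do not factorize. The questions they left open about the criterion of~\cite{FP} were answered by Fialho~\cite{Fi} and by Jansen and Kolesnikov~\cite{JK}, who also obtained sharper criteria. The exact condition is known as well: Scott and Sokal~\cite{SS} identified it with Shearer's condition~\cite{Sh} for the Lov\'asz local lemma. But it is stated in terms of partition functions, whose evaluation is the problem one started with.

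Computing the series itself meets a similar obstacle. The general methods have a cost exponential in the order $k$. For fluids, Mayer coefficients are obtained by Monte Carlo integration~\cite{SK}, and Wheatley's recursion~\cite{Wh} needs about $3^k$ operations for each value of the integrand. For polymer gases one enumerates clusters~\cite{Ba,PR,HPR}, which allows orders logarithmic in the size of the system. Clusters have recently been sampled instead, under a strengthened form of the usual convergence conditions~\cite{SA}.

The strongest result we know near the boundary of the convergence domain is due to Harvey, Srivastava and Vondr\'ak~\cite{HSV}. For $n$ polymers, each incompatible with at most $\Delta$ others, and at relative distance $\alpha$ from the boundary, they evaluate the partition function with relative error $\eps$ in deterministic time
\[
\Bigl(\frac{n}{\eps\alpha}\Bigr)^{O(\log\Delta/\sqrt\alpha)} .
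\]
They deduce a subexponential approximate test of Shearer's condition. They also show that the exponent $1/\sqrt\alpha$ is optimal for their method and that the exact test is \#P-hard.

This leaves three questions.
\begin{itemize}
\item[(Q1)] Can the term of order $k$ of a cluster expansion be computed, with a given relative error, at a cost polynomial in $k$?
\item[(Q2)] Can the true radius of convergence be found with relative error $\eps$ at a cost polynomial in $1/\eps$?
\item[(Q3)] At distance $\alpha$ from the boundary, can the expansion be summed at a cost polynomial in $1/\alpha$? Do the KS equations have a majorant of polynomial size there?
\end{itemize}
We show that the answers are affirmative for randomized algorithms.
\begin{itemize}
\item[(A1)] For abstract polymer gases all three problems are solved in time polynomial in the number of polymers and in the parameters above. Nothing is assumed about the incompatibility graph, and for (Q1) the activities need not be small.
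\item[(A2)] For lattice and continuum fluids with a non-negative pair potential, the Mayer coefficients, the radius of convergence and the pressure are computed at polynomial cost, directly in infinite volume. This covers hard spheres in every dimension.
\end{itemize}

The paper is organized as follows. Section~2 contains the definitions, the results and an outline of the method. Section~3 collects three elementary tools. Polymer gases are treated in Section~4 and fluids in Section~5. We end with some open problems.

\section{Polymer gases, fluids and results}

For $a,b\ge0$ we write $a\approx_\delta b$ if $\eee^{-\delta}b\le a\le\eee^{\delta}b$. The parameters $\eps$ and $\alpha$ lie in $(0,1]$. Each algorithm below receives a further parameter $\eta\in(0,1/2)$. Its output is correct with probability at least $1-\eta$, and its cost is also polynomial in $\log(1/\eta)$. We do not repeat this in the statements.

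\subsection{The abstract polymer gas}

Let $\La$ be a set of $n\ge1$ polymers with a symmetric and reflexive incompatibility relation $\nsim$. Let $\Gamma(\ga)=\{\ga'\in\La:\ga'\nsim\ga\}$, so that $\ga\in\Gamma(\ga)$. For $S\subset\La$ and complex activities $\zz=\{z_\ga\}$ the partition function is
\[
\Xi_S(\zz)=\sum_{\substack{I\subset S\\ I\text{ pairwise compatible}}}\ \prod_{\ga\in I}z_\ga .
\]
We write the cluster expansion as the formal series
\begin{equation}\label{F}
F(\zz)=-\log\Xi_\La(-\zz)=\sum_{j\ge1}F_j(\zz),\qquad F_j(\zz)=\sum_{|m|=j}a_m\,\zz^m ,
\end{equation}
where $m=\{m_\ga\}$ runs over multi-indices. The alternating-sign property says that $a_m\ge0$. It is reproved in Proposition~\ref{p:id}.

For positive numbers $\rr=\{\rho_\ga\}$ let $\DD_\rr=\{\zz:|z_\ga|\le\rho_\ga\text{ for all }\ga\}$, and let $R(\rr)$ be the radius of convergence of $\sum_jF_j(\rr)t^j$. It is the smallest modulus of a zero of the polynomial $t\mapsto\Xi_\La(-t\rr)$. Hence the cluster expansion converges absolutely on $\DD_\rr$ if and only if $R(\rr)>1$.

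\subsection{Results for polymer gases}

The input consists of the incompatibility graph and of positive rational numbers $\rr$. Time is measured in bit operations. Our main result answers (Q1).

\begin{theorem}\label{t:coef}
There is a randomized algorithm which, in time polynomial in the length of the input, $k$ and $1/\eps$, lists the monomials of homogeneous polynomials $\widehat F_1,\dots,\widehat F_k$, of degrees $1,\dots,k$ and with non-negative coefficients, such that
\begin{equation}\label{coef}
\bigl|\widehat F_j(\zz)-F_j(\zz)\bigr|\le\eps\,F_j(\rr)\qquad\text{for all }\zz\in\DD_\rr\text{ and }j\le k .
\end{equation}
In particular, each $F_j(\rr)$ is obtained with relative error $\eps$.
\end{theorem}

The answers to (Q2) and (Q3) follow from it.

\begin{theorem}\label{t:rad}
There are randomized algorithms for the following tasks, running in time polynomial in the length of the input and in whichever of $1/\eps$, $1/\alpha$ occur.
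\begin{itemize}
\item[(a)] Find a number $\widehat R\approx_\eps R(\rr)$.
\item[(b)] If $R(\rr)\ge1+\alpha$, find a polynomial $\widehat F$ with non-negative coefficients such that
\[
\bigl|\log\Xi_\La(\zz)+\widehat F(-\zz)\bigr|\le\eps\qquad\text{for all }\zz\in\DD_\rr .
\]
\item[(c)] If $R(\rr)\ge1+\alpha$, find sets $C_1,\dots,C_L\subset\La$ and numbers $w_1,\dots,w_L>0$ such that
\begin{equation}\label{ansatz}
\xi(X)=\exp\Bigl(\sum_{l:\,C_l\cap X\ne\emptyset}w_l\Bigr)
\end{equation}
satisfies
\begin{equation}\label{super}
\xi(X\setminus\{\ga\})+\rho_\ga\,\xi(X\cup\Gamma(\ga))\le\xi(X)\qquad\text{for all }\ga\in X\subset\La .
\end{equation}
\end{itemize}
\end{theorem}

\subsection{Repulsive fluids: definition and results}

Let $\XX$ be $\mathbb R^d$ or $\mathbb Z^d$. Let $U:\XX\to[0,\infty]$ be an even pair potential, with the temperature absorbed in it, and put $f=1-\eee^{-U}$. We assume that $C=\int f$ is positive and finite, and we rescale the Lebesgue or counting measure so that $C=1$. This amounts to measuring activities in units of $1/C$. Define
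\[
g(x_1,\dots,x_j)=(-1)^{j-1}\sum_{H}\ \prod_{\{a,b\}\in H}\bigl(-f(x_a-x_b)\bigr),
\]
where $H$ runs over the connected graphs on $\{1,\dots,j\}$. The Mayer series of the pressure is
\[
p(z)=\sum_{j\ge1}b_jz^j,\qquad b_j=\frac{(-1)^{j-1}}{j!}\int g(0,x_2,\dots,x_j)\,dx_2\cdots dx_j .
\]
Its radius of convergence $R$ satisfies $1/\eee\le R\le1$ \cite{Gr,Pe,Ru}.

In this setting an \emph{operation} is an arithmetic operation or a comparison of real numbers, a sum or difference in $\XX$, an evaluation of $f$, or a random draw from the density $f$ or from the uniform law on $[0,1]$. For hard spheres, evaluating $f$ means computing a distance, and drawing from $f$ means choosing a uniform point of a ball.

\begin{theorem}\label{t:fluid}
There are randomized algorithms that compute
\begin{itemize}
\item[(a)] numbers $\widehat b_j\approx_\eps|b_j|$ for all $j\le k$, with a number of operations polynomial in $k$ and $1/\eps$;
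\item[(b)] a number $\widehat R\approx_\eps R$, with a number of operations polynomial in $1/\eps$;
\item[(c)] the pressure $p(z)$ with additive error $\eps$, for complex $|z|\le(1-\alpha)R$, with a number of operations polynomial in $1/\alpha$ and $1/\eps$.
\end{itemize}
The polynomials depend neither on $U$ nor on $d$.
\end{theorem}

\subsection{Comments and overview of the method}

\begin{itemize}
\item[(C1)] Shearer's condition holds for a dependency graph and probabilities $\rr$ exactly when $R(\rr)>1$ \cite{SS}. By Theorem~\ref{t:rad}(a), the optimal hypothesis of the local lemma can therefore be tested in randomized polynomial time, with an inverse polynomial margin. For $\rr\equiv1$ the theorem approximates the root of smallest modulus of the independence polynomial of any graph. Applied to line graphs, it gives the largest root of the matching polynomial.

\item[(C2)] The domain in Theorem~\ref{t:rad}(b) cannot be expected to grow. Graphs of maximum degree $\Delta\ge3$ have $R(\bm1)\ge\lambda^*=(\Delta-1)^{\Delta-1}/\Delta^\Delta$ \cite{Sh,SS}. For these graphs, approximating $|\Xi_\La|$ at any fixed rational activity below $-\lambda^*$ is \#P-hard~\cite{BGGS}. So the problem is \#P-hard under the hypothesis $R(\rr)\ge1-\alpha$, for every fixed $\alpha>0$.

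\item[(C3)] A positive function satisfying \eqref{super} proves convergence on $\DD_\rr$ \cite{BFP,JK}. If all the $C_l$ are singletons, \eqref{ansatz} is the factorized majorant of~\cite{BFP} and \eqref{super} is Dobrushin's criterion. Part (c) says that polynomially many further sets recover the whole convergence domain, up to a factor $1+\alpha$.

\item[(C4)] The polynomials we obtain have high degree, and we make no claim about practical efficiency. Also, $n$ is the number of polymers. In a contour model this can be exponential in the volume.
\end{itemize}

The KS equations express the term of order $j$ as a sum of positive weights over paths of length $j$. To sample these paths efficiently one needs the reduced correlations, to orders below $j$, for every set $X$ that a path may visit. There are exponentially many such sets. The key observation is that the logarithm of a reduced correlation is the total weight of the clusters that meet $X$. At each order this is the measure of a union, so one sample of polynomial size determines it with small \emph{relative} error for \emph{all} $X$ at once. Exponentiating involves only positive terms and keeps relative errors small. Thus samples of orders below $j$ suffice to guide the sampling at order $j$. Errors do not build up from one order to the next, because an imperfect guide increases the fluctuations of the estimates but does not bias them.

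Several ingredients are borrowed. Weighted descent of a tree goes back to Rosenbluth and Rosenbluth~\cite{RR} and Knuth~\cite{Kn}. The estimator for a union is that of Karp, Luby and Madras~\cite{KLM}, and its simultaneous use for all $X$ appears in~\cite{BDF}. The refinement of rough counts by sampling is due to Sinclair and Jerrum~\cite{SJ}; see also~\cite{JSV}. Samples are stored and reused from one length to the next in the algorithm of Arenas, Croquevielle, Jayaram and Riveros~\cite{ACJR} for counting the words accepted by an automaton, which is the closest in spirit to ours.

\section{Guided sampling}

We use the Chernoff and Hoeffding inequalities in the following standard form.

\begin{proposition}\label{p:ch}
Let $\overline Y$ be the average of $N$ independent copies of a random variable $Y$ with mean $\mu$, and let $0<\delta\le1$.
\begin{itemize}
\item[(a)] If $0\le Y\le B\mu$, then $\overline Y\approx_\delta\mu$ except with probability at most $2\exp(-N\delta^2/12B)$.
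\item[(b)] If $Y$ is complex and $|Y|\le b$, then $|\overline Y-\mu|\le\delta b$ except with probability at most $4\exp(-N\delta^2/4)$.
\end{itemize}
\end{proposition}

The second tool concerns exponentiation. The formal identity $\sum_{j\ge0}\Phi_jt^j=\exp\sum_{j\ge1}\Theta_jt^j$ is equivalent to
\begin{equation}\label{exp}
\Phi_0=1,\qquad j\,\Phi_j=\sum_{i=1}^ji\,\Theta_i\,\Phi_{j-i}\quad(j\ge1).
\end{equation}

\begin{proposition}\label{p:exp}
Suppose that $\widehat\Theta_i\approx_\delta\Theta_i$ for $i\le j$, and define $\widehat\Phi_i$ from the $\widehat\Theta_i$ by \eqref{exp}. Then $\widehat\Phi_j\approx_{j\delta}\Phi_j$.
\end{proposition}

\begin{proof}
Use induction on $j$. All terms in \eqref{exp} are non-negative, and $\delta+(j-i)\delta\le j\delta$.
\end{proof}

For the third tool, consider a finite rooted tree with all leaves at depth $j$ and with positive edge weights $c(\sigma,\sigma')$. For a leaf $\omega$ let $c(\omega)$ be the product of the weights on the path from the root. The \emph{value} $\VV$ equals $1$ at the leaves and satisfies
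\[
\VV(\sigma)=\sum_{\sigma'\text{ child of }\sigma}c(\sigma,\sigma')\,\VV(\sigma')
\]
at the other nodes. A \emph{guide} is a positive function $G$ on the nodes other than the root. A \emph{guided descent} starts at the root and moves from $\sigma$ to a child $\sigma'$ with probability proportional to $c(\sigma,\sigma')G(\sigma')$. It returns the leaf $\omega$ that it reaches and the weight $W=c(\omega)/Q(\omega)$, where $Q(\omega)$ is the product of the transition probabilities used. Only the children of the visited nodes are inspected.

\begin{proposition}\label{p:guide}
\begin{itemize}
\item[(a)] For every guide and every function $\psi$ on the leaves, $\mathbb E\bigl[W\psi(\omega)\bigr]=\sum_\omega c(\omega)\psi(\omega)$.
\item[(b)] If $G\approx_\theta\VV$ at all nodes other than the root, then $W\approx_{2j\theta}\VV(\mathrm{root})$ for every outcome.
\end{itemize}
\end{proposition}

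\begin{proof}
Each leaf $\omega$ is reached with probability $Q(\omega)>0$, which gives (a). In (b), each transition probability is $\approx_{2\theta}c(\sigma,\sigma')\VV(\sigma')/\VV(\sigma)$. The product telescopes, so $Q(\omega)\approx_{2j\theta}c(\omega)/\VV(\mathrm{root})$.
\end{proof}

\section{Kirkwood-Salsburg sampling for the polymer gas}

\subsection{Paths and clusters}

For $X\subset\La$ consider the reduced correlation at activity $-\zz$,
\[
\phi(X;\zz)=\frac{\Xi_{\La\setminus X}(-\zz)}{\Xi_\La(-\zz)}=\sum_{j\ge0}\Phi_j(X;\zz),
\]
where $\Phi_j$ is homogeneous of degree $j$. We abbreviate $\Phi_j(X)=\Phi_j(X;\rr)$. Put $m(X)=\sum_{\ga\in X}m_\ga$ and
\[
\Theta_j(X)=\sum_{|m|=j,\ m(X)\ge1}a_m\,\rr^m .
\]
Removing $X$ from $\La$ is the same as setting its activities to zero. Hence \eqref{F} gives $\sum_j\Phi_j(X)t^j=\exp\sum_j\Theta_j(X)t^j$, and the two sequences are related by \eqref{exp}.

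Let $\ga\in X$. Splitting the configurations in $(\La\setminus X)\cup\{\ga\}$ according to whether they contain $\ga$ gives the KS equation, as in~\cite{BFP}:
\begin{equation}\label{KS}
\phi(X;\zz)=\phi(X\setminus\{\ga\};\zz)+z_\ga\,\phi(X\cup\Gamma(\ga);\zz).
\end{equation}
Fix an order on $\La$ and put $X^\ga=\{\ga'\in X:\ga'\ge\ga\}\cup\Gamma(\ga)$. We use \eqref{KS} to remove the polymers of $X$ in increasing order. Since $\phi(\emptyset;\zz)=1$, we get
\begin{equation}\label{KSj}
\Phi_j(X;\zz)=\sum_{\ga\in X}z_\ga\,\Phi_{j-1}(X^\ga;\zz)\qquad(j\ge1).
\end{equation}

A \emph{path} of length $j$ from $X$ is a sequence $\omega=(\ga_1,\dots,\ga_j)$ with $\ga_a\in X_{a-1}$, where $X_0=X$ and $X_a=(X_{a-1})^{\ga_a}$. Write $\zz^\omega=z_{\ga_1}\cdots z_{\ga_j}$, and let $m_\omega$ be the multi-index counting the occurrences of each polymer. Let $\Omega_j(\ga)$ be the set of paths of length $j$ from $\{\ga\}$. They all begin with $\ga$.

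\begin{proposition}\label{p:id}
For $j\ge1$ and $|m|=j$, exactly $m_\ga a_m$ paths $\omega\in\Omega_j(\ga)$ have $m_\omega=m$. Consequently $a_m\ge0$ and
\begin{equation}\label{union}
F_j(\zz)=\frac1j\sum_{\ga\in\La}\ \sum_{\omega\in\Omega_j(\ga)}\zz^\omega,\qquad
\Theta_j(X)=\sum_{\ga\in X}\ \sum_{\omega\in\Omega_j(\ga)}\frac{\rr^\omega}{m_\omega(X)} .
\end{equation}
In the last sum, $1\le m_\omega(X)\le j$.
\end{proposition}

\begin{proof}
Iterating \eqref{KSj} gives $\Phi_j(\{\ga\};\zz)=\sum_{\omega\in\Omega_j(\ga)}\zz^\omega$. On the other hand, $\partial F/\partial z_\ga=\phi(\Gamma(\ga);\zz)$, so \eqref{KS} gives $\phi(\{\ga\};\zz)=1+z_\ga\,\partial F/\partial z_\ga$. Comparing coefficients proves the first assertion. To obtain \eqref{union}, sum $m_\ga a_m$ over $\ga\in\La$, respectively over $\ga\in X$.
\end{proof}

Let $\TT_j(\ga)$ be the tree of the paths of length at most $j$ from $\{\ga\}$. The edge that appends a polymer $\ga'$ has weight $\rho_{\ga'}$. The sets $X_a$ are never empty, so the set of leaves is $\Omega_j(\ga)$. By \eqref{KSj}, a node at depth $a$ has value $\Phi_{j-a}(X_a)$.

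\subsection{The algorithm and the proof of Theorem~\ref{t:coef}}

Put $\delta=\min\{\eps/10,\,1/(2k^2)\}$. The sample size $N$ is fixed below. The algorithm has stages $j=1,\dots,k$. Stage $j$ stores a sample, which defines a function $\widehat\Theta_j$ on the subsets of $\La$. The functions $\widehat\Phi_i$ are defined from the $\widehat\Theta_i$ by \eqref{exp}. These functions are evaluated when needed and are never tabulated.

\medskip\noindent\textbf{Stage $j$.} For each $\ga\in\La$ perform $N$ independent guided descents of $\TT_j(\ga)$, with the guide $\widehat\Phi_{j-a}(X_a)$ at depth $a\ge1$. This guide involves only the earlier stages. Let $(\omega_{\ga,l},W_{\ga,l})$, $l\le N$, be the results. Round each weight to a number $\widetilde W_{\ga,l}\approx_{\delta/2}W_{\ga,l}$ with $O(\log(1/\delta))$ significant binary digits. Store the paths and the rounded weights, and set
\begin{equation}\label{est}
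\widehat\Theta_j(X)=\sum_{\ga\in X}\frac1N\sum_{l=1}^N\frac{\widetilde W_{\ga,l}}{m_{\omega_{\ga,l}}(X)},\qquad
\widehat F_j(\zz)=\frac1j\sum_{\ga\in\La}\frac1N\sum_{l=1}^N\widetilde W_{\ga,l}\,\frac{\zz^{\omega_{\ga,l}}}{\rr^{\omega_{\ga,l}}} .
\end{equation}

\medskip
Call stage $j$ \emph{successful} if $\widehat\Theta_j(X)\approx_\delta\Theta_j(X)$ for every $X\subset\La$ and \eqref{coef} holds for this $j$. We condition on the outcome of the stages before $j$ and assume that they were all successful.

\medskip\noindent\textbf{Claim 1:} \emph{Every descent of $\TT_j(\ga)$ returns a weight $W\approx_1\Phi_j(\{\ga\})$.}

\smallskip\noindent
By Proposition~\ref{p:exp} the guide is $\approx_{k\delta}$ the value at each node. Apply Proposition~\ref{p:guide}(b) and note that $2k^2\delta\le1$.

\medskip\noindent\textbf{Claim 2:} \emph{We have $\widehat\Theta_j(X)\approx_\delta\Theta_j(X)$ for all $X$, except with probability at most $n2^{n+1}\exp(-N\delta^2/144k)$.}

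\smallskip\noindent
Fix $X$ and $\ga\in X$, and let $Y=W/m_\omega(X)$ for one descent of $\TT_j(\ga)$. By Proposition~\ref{p:guide}(a),
\[
\mathbb E\,Y=\sum_{\omega\in\Omega_j(\ga)}\frac{\rr^\omega}{m_\omega(X)}\ \ge\ \frac{\Phi_j(\{\ga\})}{k}.
\]
By Claim~1, $0\le Y\le3k\,\mathbb E\,Y$. Apply Proposition~\ref{p:ch}(a) with accuracy $\delta/2$, and take a union bound over the pairs $(X,\ga)$. Rounding costs another $\delta/2$. Summing over $\ga\in X$ and using \eqref{union} proves the claim.

\medskip\noindent\textbf{Claim 3:} \emph{Inequality \eqref{coef} holds for this $j$, except with probability at most $4n(3k/\delta)^{2n}\exp(-N\delta^2/4)$.}

\smallskip\noindent
Use the variables $z_\ga/\rho_\ga$, which range over the unit polydisc. This polydisc has a $(\delta/k)$-net for the maximum norm with at most $(3k/\delta)^{2n}$ points. Fix $\ga$ and write $\Phi=\Phi_j(\{\ga\})$. The variable $W\zz^\omega/\rr^\omega$ has mean $\Phi_j(\{\ga\};\zz)$ and modulus at most $3\Phi$. By Proposition~\ref{p:ch}(b), outside an event of the stated probability, its empirical average is within $3\delta\Phi$ of its mean for every $\ga$ and every point of the net.

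Moving to a nearest point of the net changes each $\zz^\omega/\rr^\omega$ by at most $\delta$. It therefore changes the average by at most $3\delta\Phi$ and the mean by at most $\delta\Phi$. Rounding adds at most $3\delta\Phi$. The total error is at most $10\delta\Phi$. Since $\sum_\ga\Phi_j(\{\ga\})=jF_j(\rr)$, the claim follows.

\medskip
By Claims 2 and 3, for a suitable $N=O\bigl(kn\delta^{-2}\log(k/\delta\eta)\bigr)$ all stages are successful with probability at least $1-\eta/2$.

It remains to bound the time. There are $knN$ descents, and each evaluates the guide at no more than $kn$ nodes. One evaluation scans at most $knN$ stored paths and applies \eqref{exp}; it starts no new descent. The number of arithmetic operations is therefore polynomial.

As for the length of the numbers, $\Phi_j(\{\ga\})$ lies between $(\min\rho_\ga)^j$ and $(n\max\rho_\ga)^j$. By Claim~1, as long as the stages succeed, the stored weights are dyadic rationals of polynomially bounded length. The guides are polynomials of degree at most $k$ in the stored weights. So the guides, the transition probabilities and the new weights can be computed exactly in polynomial time. A distribution with rational probabilities is sampled exactly from fair bits by rejection, each trial succeeding with probability at least $1/2$. Stopping the algorithm after a suitable polynomial time thus adds at most $\eta/2$ to the probability of failure. \qed

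\subsection{Proof of Theorem~\ref{t:rad}}

Write $R=R(\rr)$ and $\Xi_\La(-t\rr)=\prod_{i=1}^n(1-\lambda_it)$, where some $\lambda_i$ may vanish. Then $\max_i|\lambda_i|=1/R$.

\medskip\noindent(a) Let $h_k=\Phi_k(\La)$. This is the coefficient of $t^k$ in $\prod_i(1-\lambda_it)^{-1}$, so $h_k\le(k+1)^nR^{-k}$. Since $\Theta_i(X)\le\Theta_i(\La)$, formula \eqref{exp} gives $\Phi_l(X)\le h_l$ for every $X$. Applying \eqref{KSj} $k$ times to $\Phi_{k+l}(\La)$ then yields $h_{k+l}\le h_kh_l$. By Fekete's lemma, $h_k^{1/k}\ge\lim_lh_l^{1/l}=1/R$. Therefore
\[
(k+1)^{-n/k}\,R\ \le\ h_k^{-1/k}\ \le\ R .
\]
Take the least $k$ with $n\log(k+1)/k\le\eps/3$. Theorem~\ref{t:coef}, with error $\eps/4$, gives $\widehat F_j(\rr)\approx_{\eps/3}F_j(\rr)=\Theta_j(\La)$ for $j\le k$. Proposition~\ref{p:exp} then gives a number $\widehat h_k\approx_{k\eps/3}h_k$. Any rational $\widehat R\approx_{\eps/3}\widehat h_k^{-1/k}$ has the required accuracy.

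\medskip\noindent(b) We have $F_j(\rr)=j^{-1}\sum_i\lambda_i^j\le n(1+\alpha)^{-j}$. Hence $\sum_jF_j(\rr)\le n/\alpha$, and the terms with $j>k$ add up to at most $(n/\alpha)(1+\alpha)^{-k}$. The latter is at most $\eps/2$ for some $k=O\bigl(\alpha^{-1}\log(2n/\alpha\eps)\bigr)$. Apply Theorem~\ref{t:coef} with error $\eps\alpha/2n$ and let $\widehat F=\widehat F_1+\dots+\widehat F_k$.

\medskip\noindent(c) Let $\rr'=(1+\alpha/2)\rr$, so that $R(\rr')\ge1+\alpha/3$. Put $\theta=\alpha/8n$. By (b) we can find $\widehat F$ with $|\widehat F-F|\le\theta$ on $\DD_{\rr'}$. For each monomial of $\widehat F$, let $C_l$ be the set of its variables and $w_l$ its value at $\rr'$. Add the $n$ singletons, each with weight $2\theta$.

Let $\rr'_X$ be $\rr'$ with the activities in $X$ set to zero. Then
\[
\log\xi(X)=\widehat F(\rr')-\widehat F(\rr'_X)+2\theta|X|,\qquad
\log\phi(X;\rr')=F(\rr')-F(\rr'_X).
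\]
For $\ga\in X$ it follows that
\[
\frac{\xi(X\setminus\{\ga\})}{\xi(X)}\le\frac{\phi(X\setminus\{\ga\};\rr')}{\phi(X;\rr')},\qquad
\frac{\xi(X\cup\Gamma(\ga))}{\xi(X)}\le\eee^{2n\theta}\,\frac{\phi(X\cup\Gamma(\ga);\rr')}{\phi(X;\rr')} .
\]
As $\eee^{2n\theta}\rho_\ga\le\rho'_\ga$, equation \eqref{KS} at $\rr'$ gives \eqref{super}. \qed

\section{Kirkwood-Salsburg sampling for repulsive fluids}

For a fluid, each step of a path has infinitely many continuations. We shall replace them by polynomially many random ones, after which the argument of Section~4 applies. The additional ingredient is Proposition~\ref{p:flat}, which shows that no continuation is much heavier than the average.

\subsection{Paths and clusters}

Write $f_y(x)=f(x-y)$, $\|u\|=\int u$ for $u\ge0$, and
\[
\pi_j=(j+1)\,|b_{j+1}|\qquad(j\ge0).
\]

We first recall a tree identity of Penrose type (see \cite{SS,PY}). Give the pairs of $\{0,\dots,j\}$ distinct real labels. For a tree $T$ on this set, let $E(T)$ be the set of pairs outside $T$ whose label exceeds all the labels on the path of $T$ joining their ends. The connected graphs with minimum spanning tree $T$ are obtained by adding to $T$ any subset of $E(T)$. Hence
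\begin{equation}\label{tree}
g(x_0,\dots,x_j)=\sum_T\ \prod_{\{a,b\}\in T}f(x_a-x_b)\prod_{\{a,b\}\in E(T)}\bigl(1-f(x_a-x_b)\bigr).
\end{equation}
Thus $g\ge0$, and Cayley's formula gives
\begin{equation}\label{pi}
\pi_j=\frac1{j!}\int g(0,y_1,\dots,y_j)\,dy_1\cdots dy_j\ \le\ \frac{(j+1)^{j-1}}{j!}\ \le\ \eee^j .
\end{equation}

The sets $X$ of Section~4 are replaced by integrable functions $v:\XX\to[0,1]$. Put
\begin{equation}\label{Thv}
\Theta_j(v)=\frac1{j!}\int g(x_1,\dots,x_j)\Bigl[1-\prod_{a=1}^j\bigl(1-v(x_a)\bigr)\Bigr]dx_1\cdots dx_j .
\end{equation}
This is at most $\|v\|\pi_{j-1}$. Define $\Phi_j(v)$ by \eqref{exp}. For $s\in[0,1]$ and $y\in\XX$ let
\[
v^{s,y}=1-(1-sv)(1-f_y).
\]

A \emph{path} is now a finite sequence $\sigma$ of pairs $(s,y)$, and $|\sigma|$ denotes its length. We attach two functions to each path, by
\[
v_\emptyset=u_\emptyset=f_0,\qquad v_{\sigma,(s,y)}=(v_\sigma)^{s,y},\qquad u_{\sigma,(s,y)}=s\,u_\sigma+f_y .
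\]
Since $\max\{sv,f_y\}\le v^{s,y}\le sv+f_y$, induction gives
\begin{equation}\label{env}
v_\sigma\le u_\sigma\le(|\sigma|+1)\,v_\sigma .
\end{equation}
The function $u_\sigma$ is an explicit combination of $|\sigma|+1$ translates of $f$. So $\|u_\sigma\|$ is known, and we can draw from the density $u_\sigma/\|u_\sigma\|$.

On the paths $\omega=((s_1,y_1),\dots,(s_j,y_j))$, with initial segments $\omega_0=\emptyset,\omega_1,\dots,\omega_j=\omega$, define the measure
\[
\nu_j(d\omega)=\prod_{a=1}^jv_{\omega_{a-1}}(y_a)\,ds_a\,dy_a .
\]
The next identities are a form of the interpolation of Brydges and Federbush~\cite{BF}.

\begin{proposition}\label{p:idc}
For $j\ge1$,
\begin{equation}\label{KSc}
\Phi_j(v)=\int_0^1ds\int dy\ v(y)\,\Phi_{j-1}(v^{s,y}).
\end{equation}
Moreover $\Phi_j(f_y)=\pi_j$ for every $y$, and for bounded symmetric $\psi(y_1,\dots,y_j)$,
\begin{equation}\label{sym}
\int\psi\,d\nu_j=\frac1{j!}\int g(0,y_1,\dots,y_j)\,\psi(y_1,\dots,y_j)\,dy_1\cdots dy_j .
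\end{equation}
\end{proposition}

\begin{proof}
For integrable $\zeta:\XX\to[0,1]$ consider the formal series
\[
Z(\zeta)=\sum_{j\ge0}\frac{(-t)^j}{j!}\int\prod_{a<b}\bigl(1-f(x_a-x_b)\bigr)\prod_{a=1}^j\zeta(x_a)\,dx_a .
\]
Mayer's formal identities~\cite{Ru} read
\begin{align}
-\log Z(\zeta)&=\sum_{j\ge1}\frac{t^j}{j!}\int g(x_1,\dots,x_j)\prod_a\zeta(x_a)\,dx_a,\label{M1}\\
\frac{Z((1-f_0)\zeta)}{Z(\zeta)}&=\sum_{j\ge0}\frac{t^j}{j!}\int g(0,y_1,\dots,y_j)\prod_a\zeta(y_a)\,dy_a.\label{M2}
\end{align}
Define $\Phi^\zeta_j(v)$ like $\Phi_j(v)$, with each $dx_a$ in \eqref{Thv} replaced by $\zeta(x_a)dx_a$. By \eqref{M1}, $\sum_j\Phi_j^\zeta(v)t^j=Z((1-v)\zeta)/Z(\zeta)$. Differentiation term by term gives
\[
\frac{d}{ds}Z\bigl((1-sv)\zeta\bigr)=t\int v(y)\,\zeta(y)\,Z\bigl((1-v^{s,y})\zeta\bigr)\,dy .
\]
Integrate over $s\in[0,1]$ and divide by $Z(\zeta)$. This gives \eqref{KSc} for $\Phi^\zeta$, with $\zeta(y)dy$ in place of $dy$. Letting $\zeta\uparrow1$ proves \eqref{KSc}, by monotone convergence. The same limit in \eqref{M2}, together with translation invariance, gives $\Phi_j(f_y)=\pi_j$.

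Iterating the recursion for $\Phi^\zeta$ gives $\Phi^\zeta_j(f_0)=\int\prod_a\zeta(y_a)\,d\nu_j$. By \eqref{M2}, this is \eqref{sym} for $\psi=\prod_a\zeta(y_a)$. By polarization such products determine a finite symmetric measure, and \eqref{sym} follows.
\end{proof}

We can now write the analogue of \eqref{union}. Let $\sigma$ be a path, and let $\omega$ be a path of length $j\ge0$ with points $y_1,\dots,y_j$. Put $y_0=0$. For $x$ with $u_\sigma(x)>0$ define
\[
\chi_\sigma(x,\omega)=\frac{1-\prod_{a=0}^j\bigl(1-v_\sigma(x+y_a)\bigr)}{\sum_{a=0}^ju_\sigma(x+y_a)},\qquad
\psi_\sigma(\omega)=\int\frac{u_\sigma(x)}{\|u_\sigma\|}\,\chi_\sigma(x,\omega)\,dx .
\]
The numerator of $\chi_\sigma$ lies between the maximum and the sum of the numbers $v_\sigma(x+y_a)$. By \eqref{env},
\begin{equation}\label{chi}
\frac1{(|\sigma|+1)(j+1)}\le\chi_\sigma\le1 ,
\end{equation}
and the same bounds hold for $\psi_\sigma$. Now multiply and divide the integrand of \eqref{Thv} by $\sum_au_\sigma(x_a)$; where this sum vanishes, so does the integrand. Symmetry, translation invariance and \eqref{sym} give
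\begin{equation}\label{unionc}
\Theta_{j+1}(v_\sigma)=\|u_\sigma\|\int\psi_\sigma\,d\nu_j .
\end{equation}
As $\nu_j$ has mass $\pi_j$, we obtain in particular
\begin{equation}\label{low}
l\,\Theta_l(v_\sigma)\ \ge\ \frac{\|u_\sigma\|}{|\sigma|+1}\,\pi_{l-1}\qquad(l\ge1).
\end{equation}

\begin{proposition}\label{p:flat}
If $|\sigma|<k$ and $1\le i\le k$, then for all $s$ and $y$,
\[
\|u_\sigma\|\,\Phi_{i-1}\bigl(v_{\sigma,(s,y)}\bigr)\le k^2\,\Phi_i(v_\sigma).
\]
\end{proposition}

\begin{proof}
Since $1-AB\le(1-A)+(1-B)$ for $A,B\in[0,1]$, we have $\Theta_l(v^{s,y})\le\Theta_l(v)+\Theta_l(f_y)$ for every $l$. Exponentiating,
\[
\Phi_{i-1}\bigl(v_{\sigma,(s,y)}\bigr)\le\sum_{l=1}^i\pi_{l-1}\,\Phi_{i-l}(v_\sigma).
\]
Multiply by $\|u_\sigma\|$ and use \eqref{low} and \eqref{exp}. The right side becomes at most $k\sum_{l=1}^il\,\Theta_l(v_\sigma)\Phi_{i-l}(v_\sigma)=k\,i\,\Phi_i(v_\sigma)$.
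\end{proof}

\subsection{The algorithm and the proof of Theorem~\ref{t:fluid}(a)}

Put $\delta=\min\{\eps,1/(2k^2)\}$ and let $M\ge2$. For $0\le j<k$ define a random tree $\TT_j$ of depth $j$, whose nodes carry paths. The root carries the empty path. A node $\sigma$ of depth less than $j$ has $M$ independent children $(\sigma,(s,y))$, with $s$ uniform and $y$ drawn from $u_\sigma/\|u_\sigma\|$. The edge to such a child has weight
\[
\frac{\|u_\sigma\|}{M}\,\frac{v_\sigma(y)}{u_\sigma(y)},
\]
which is almost surely positive by \eqref{env}. Each tree has at most $M^k$ nodes, and we take the $k$ trees independent.

Let $\psi$ be a function on the paths of length $j$. Define $J_\psi=\psi$ on these paths and, on shorter ones,
\[
J_\psi(\sigma)=\int_0^1ds\int dy\ v_\sigma(y)\,J_\psi(\sigma,(s,y)).
\]
Thus $J_\psi(\emptyset)=\int\psi\,d\nu_j$, and $J_1(\sigma)=\Phi_{j-|\sigma|}(v_\sigma)$ by \eqref{KSc}. Define $\widehat J_\psi$ on $\TT_j$ by the same recursion, with the integral replaced by the weighted sum over the children. Then $\widehat J_1$ is the value $\VV$ of Section~3.

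\begin{proposition}\label{p:disc}
Let $k^{-2}\le\psi\le1$. Then $\widehat J_\psi\approx_{\delta/2}J_\psi$ at all nodes of $\TT_j$, except with probability at most $2M^k\exp(-M\delta^2/48k^6)$.
\end{proposition}

\begin{proof}
Condition on the path $\sigma$ carried by a given internal node, and let $i=j-|\sigma|$. The weighted sum of $J_\psi$ over its children is the average of $M$ independent copies of
\[
Y=\|u_\sigma\|\,\frac{v_\sigma(y)}{u_\sigma(y)}\,J_\psi(\sigma,(s,y)),
\]
and $\mathbb E\,Y=J_\psi(\sigma)$. We have $k^{-2}J_1\le J_\psi\le J_1$. So Proposition~\ref{p:flat} gives $Y\le k^2\Phi_i(v_\sigma)\le k^4J_\psi(\sigma)$. By Proposition~\ref{p:ch}(a), the average is $\approx_{\delta/2k}J_\psi(\sigma)$ except with probability at most $2\exp(-M\delta^2/48k^6)$. If no internal node is exceptional, induction from the leaves gives $\widehat J_\psi(\sigma)\approx_{i\delta/2k}J_\psi(\sigma)$.
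\end{proof}

The algorithm has stages $j=0,\dots,k-1$. Stage $j$ defines a number $\widehat\Theta_{j+1}(\sigma)$ at each node $\sigma$ of the later trees. The numbers $\widehat\Phi_i(\sigma)$ are derived from these by \eqref{exp}.

\medskip\noindent\textbf{Stage $j$.} Perform $N$ independent guided descents of $\TT_j$ with the guide $\widehat\Phi_{j-|\sigma|}(\sigma)$, and store the results $(\omega_l,W_l)$. For $j=0$ the path is empty and the weight is $1$. Set
\[
\widehat\pi_j=\frac1N\sum_{l=1}^NW_l,\qquad
\widehat\Theta_{j+1}(\sigma)=\frac{\|u_\sigma\|}{N}\sum_{l=1}^NW_l\,\chi_\sigma(x_{\sigma,j,l},\omega_l),
\]
where the points $x_{\sigma,j,l}$ are drawn independently from $u_\sigma/\|u_\sigma\|$. Output $\widehat b_{j+1}=\widehat\pi_j/(j+1)$.

\medskip
The children of a node and the points $x_{\sigma,j,l}$ are generated only when first needed, and are then kept. There are $kN$ descents, and each inspects at most $kM$ nodes. The guide at one node needs at most $kN$ values of $\chi_\sigma$, each costing $O(k^2)$ operations. So the cost is polynomial in $k$, $M$ and $N$. In the analysis we may regard all the trees as generated in advance.

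\medskip\noindent\textbf{Claim 1:} \emph{Except with probability at most $2k^2M^{2k}\exp(-M\delta^2/48k^6)$, the conclusion of Proposition~\ref{p:disc} holds in every $\TT_j$, for $\psi=1$ and for every $\psi_\sigma$ with $\sigma$ a node of a later tree.}

\smallskip\noindent
The later trees are independent of $\TT_j$. Given these trees there are at most $kM^k$ functions to consider, and by \eqref{chi} they take values in $[k^{-2},1]$. A union bound proves the claim.

\medskip
From now on we condition on trees with this property. Call stage $j$ successful if $\widehat\pi_j\approx_\delta\pi_j$ and $\widehat\Theta_{j+1}(\sigma)\approx_\delta\Theta_{j+1}(v_\sigma)$ at all nodes of the later trees.

\medskip\noindent\textbf{Claim 2:} \emph{Given successful earlier stages, stage $j$ fails with probability at most $2kM^k\exp(-N\delta^2/144k^2)$.}

\smallskip\noindent
Let $\sigma$ be a node of $\TT_j$ other than the root, and let $i=j-|\sigma|$. Proposition~\ref{p:exp} and Claim~1 give
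\[
\widehat\Phi_i(\sigma)\approx_{i\delta}\Phi_i(v_\sigma)\approx_{\delta/2}\VV(\sigma).
\]
So the guide is $\approx_{k\delta}\VV$, and $W_l\le3\VV(\mathrm{root})$ by Proposition~\ref{p:guide}(b).

Now fix a node $\sigma$ of a later tree. The variables $W_l\,\chi_\sigma(x_{\sigma,j,l},\omega_l)$ are independent and identically distributed. By Proposition~\ref{p:guide}(a) their mean is $\widehat J_{\psi_\sigma}(\mathrm{root})$, which is at least $k^{-2}\VV(\mathrm{root})$. Proposition~\ref{p:ch}(a) therefore applies with $B=3k^2$. It shows that their average is $\approx_{\delta/2}$ their mean, except with probability at most $2\exp(-N\delta^2/144k^2)$. By Claim~1 and \eqref{unionc}, the mean is $\approx_{\delta/2}\Theta_{j+1}(v_\sigma)/\|u_\sigma\|$. The same argument with $1$ in place of $\chi_\sigma$ treats $\widehat\pi_j$. A union bound proves the claim.

\medskip
Choose first $M$ and then $N$, both polynomial in $k$, $1/\delta$ and $\log(1/\eta)$, so that the bound in Claim~1 is at most $\eta/2$ and the bound in Claim~2 is at most $\eta/2k$. Then all stages succeed with probability at least $1-\eta$. \qed

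\subsection{The radius of convergence}

To deduce (b) we must locate $R$ from finitely many coefficients, at a rate independent of the potential. The first inequality below is of the type found by Penrose~\cite{Pe}. The second is proved by cutting trees into pieces of comparable size, a device used for lattice trees in~\cite{JvR}.

\begin{proposition}\label{p:rate}
For all $j\ge0$ and $k\ge1$,
\begin{equation}\label{two}
\pi_jR^{j+1}\le\eee\,(j+1),\qquad\qquad\sum_{i=k}^{3k}\pi_iR^i\ge\frac1{3\eee k}.
\end{equation}
Consequently $r_k=\min_{k\le j\le3k}\pi_j^{-1/j}$ satisfies $|\log(r_k/R)|\le k^{-1}\log(30k^2)$.
\end{proposition}

\begin{proof}
The series $\Pi(t)=\sum_j\pi_jt^j$ has radius of convergence $R$. By \eqref{exp} for $v=f_0$ and \eqref{low} for the empty path,
\[
j\,\pi_j\ge\sum_{l=1}^j\pi_{l-1}\pi_{j-l}.
\]
Thus $\Pi'\ge\Pi^2$ on $[0,R)$, that is, $(1/\Pi)'\le-1$. Since $1/\Pi>0$ there, we get $\Pi(t)\le1/(R-t)$. Taking $t=jR/(j+1)$ proves the first inequality.

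For the second, choose the labels in \eqref{tree} independent and uniform. Let $I(T)$ be the term of $T$, averaged over the labels and integrated over all points but one. It depends only on the isomorphism class of $T$, and $j!\,\pi_j=\sum_TI(T)$.

Suppose that the edges of $T$ are partitioned into subtrees $T_1,\dots,T_r$, which we call blocks. Then
\begin{equation}\label{sub}
I(T)\le I(T_1)\cdots I(T_r).
\end{equation}
Indeed, drop the factors $1-f$ of the pairs that do not lie in one block. Take the differences $x_a-x_b$ along the edges of $T$ as integration variables. Two blocks share at most one vertex, so the remaining factors of different blocks depend on disjoint sets of variables and of labels.

Every tree with at least $k$ edges has such a partition into blocks with between $k$ and $3k$ edges. To see this, suppose that it has more than $3k$ edges, root it, and take a deepest vertex with at least $k$ edges below it. Each branch at this vertex has at most $k$ edges. Some union of these branches therefore has between $k$ and $2k$ edges. Removing it leaves a tree with more than $k$ edges, and we conclude by induction.

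Let $Y(t)$ be the exponential generating function, in the non-root vertices, of rooted trees equipped with such a partition and weighted by the right side of \eqref{sub}. The tree without edges is included. Then $\pi_j$ is at most the coefficient of $t^j$ in $Y$, for every $j\ge k$. The blocks containing the root form a set, and each of their other vertices is the root of a structure of the same kind. Hence
\[
Y=\exp A(tY),\qquad\text{where }A(x)=\sum_{i=k}^{3k}\pi_ix^i .
\]
The series $Y$ is the increasing limit of the iterates of this equation, starting from $1$. Suppose that $A(t)\le1/(3\eee k)$. Then $y=\eee^{1/3k}$ satisfies $\exp A(ty)\le\exp(\eee A(t))\le y$. So $Y(t)\le y$, and $t\le R$. Thus $A(t)>1/(3\eee k)$ for all $t>R$, and the second inequality follows by continuity.

Finally, $R\ge1/\eee$ by \eqref{pi}. So \eqref{two} gives $\pi_jR^j\le30k$ for all $j\in[k,3k]$, and $\pi_jR^j\ge1/(30k^2)$ for at least one such $j$. This proves the last assertion.
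\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fluid}(b) and (c)]
For (b), take the least $k$ with $k^{-1}\log(30k^2)\le\eps/3$. Use (a) to compute $\widehat\pi_j\approx_{\eps/3}\pi_j$ for $j\le3k$. By bisection find $\widehat R\approx_{\eps/3}\min_{k\le j\le3k}\widehat\pi_j^{-1/j}$. Then $\widehat R\approx_\eps R$ by Proposition~\ref{p:rate}.

For (c), the first inequality in \eqref{two} gives $|b_jz^j|\le\eee(1-\alpha)^j$. The sign of $b_j$ is $(-1)^{j-1}$. So it suffices to keep $O\bigl(\alpha^{-1}\log(2/\alpha\eps)\bigr)$ terms and to compute each of them by (a), with relative error $\eps\alpha/2\eee$.
\end{proof}

\section{Conclusion}

The KS equations involve exponentially many unknowns, and the classical criteria deal with this by prescribing a simple form for a majorant. The arguments above show that for repulsive systems the exact solution itself has a short approximate description, namely a sample of clusters, and that the equations can be used to build it. This gives the coefficients of the expansion, its radius of convergence and its sum in randomized polynomial time.

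Three problems remain open. We do not know whether the algorithms can be made deterministic, or whether the majorant of Theorem~\ref{t:rad}(c) can be chosen so that \eqref{super} is checkable in deterministic polynomial time. For subset polymers one would like a cost polynomial in the volume rather than in the number of polymers. Finally, the proofs depend on the alternating-sign property. They do not give relative approximations for potentials with an attractive part, nor for virial coefficients, where cancellations occur.

\end{document}
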